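\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\KK{\mathbb K}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\X{\mathcal X}
\def\E{\mathcal E}
\def\n{\mathfrak n}
\def\e{\mathrm e}
\def\d{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\textbf{Analytic continuation and spectral type for convolution operators on hyperbolic groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H_\mu$ be a selfadjoint convolution operator with an exponential moment on a Gromov hyperbolic group. We prove
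that its Green function continues analytically through the spectrum outside a compact set of measure zero, which
contains the singular spectrum. For finitely supported $\mu$ on $C'(1/42)$ small cancellation groups, and on random
groups of density less than $1/12$, we prove that the singular spectrum is finite. It follows that every Cayley graph
of a generic finitely presented group has purely absolutely continuous spectrum.
\end{abstract}

\section{Introduction}

The Lebesgue decomposition of spectral measures splits the Hilbert space of a selfadjoint operator $H$ into three
invariant subspaces $\H_{\rm ac}(H)$, $\H_{\rm sc}(H)$ and $\H_{\rm p}(H)$. We write $\sigma_{\rm ac}(H)$ for the
spectrum of $H$ in the first one, and $\sigma_{\rm s}(H)$ for its spectrum in the sum of the other two.

For convolution by an exponentially decaying function on $\Z^d$, these sets are well understood, since the Fourier
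transform of the function is analytic. On a noncommutative group there is usually no such tool. M\u antoiu and Tiedra
de Aldecoa \cite{MT} obtained restrictions on the singular subspace from commutators with morphisms of the group into
$\R$. Their theorem requires commutation relations between the measure and its products with the morphism, and it
gives no information when there are no nonzero morphisms. Some hypothesis is unavoidable: the lamplighter group has a
Cayley graph with dense pure point spectrum \cite{GZ}.

In this article the hypothesis is geometric. We assume that the group is hyperbolic, and we ask for neither positivity
nor commutation relations. Our first theorem says that the Green function has a convergent Puiseux expansion at every
real point outside a compact null set $\E_\mu$. Away from $\E_\mu$ the spectrum is therefore purely absolutely
continuous, with a piecewise analytic density. Our second theorem says that $\E_\mu$ is finite for finitely supported
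$\mu$ on a class of groups containing the generic finitely presented groups. For these generic groups the spectral
type of every scalar finitely supported convolution operator is then completely determined.

The results are stated and discussed in Section \ref{s2} and proved in Section \ref{s3}. Section \ref{s4} contains the
examples, including an extension to certain locally compact groups and to coverings of compact manifolds.

For finitely supported $\mu$ on virtually free groups the Green function is algebraic, which excludes singular
continuous spectrum \cite{Ao,Sa,ABS}. The lack of corresponding information even for hyperbolic tilings is pointed out
in \cite{KLW}. Eigenvalues can be excluded by the Atiyah conjecture when it is known \cite{Li,Sc,JZ}, or by monotone
labellings \cite{BSV}; Nachmias \cite{Na} has done this for all regular hyperbolic tilings. Bordenave \cite{Bo}
obtains logarithmic moduli of continuity for spectral measures on indicable groups. Becker and Oltman \cite{BO} find
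absolutely continuous spectrum for random Schr\"odinger operators on a hyperbolic tiling. For symmetric finitely
supported random walks on non-elementary hyperbolic groups, Gou\"ezel \cite{Go} determines the leading singularity of
the Green function at the top of the spectrum.

\section{The main results}\label{s2}

\subsection{Statement of the main results}

Let $\Gamma$ be a hyperbolic group with identity $e$, word length $|\cdot|$ and distance $d(x,y)=|x^{-1}y|$. We allow
coefficients in $M_N(\C)$, with the Hilbert--Schmidt norm, also written $|\cdot|$. For $\kappa>0$, let $\ell^1_\kappa$
be the convolution algebra of functions $\mu:\Gamma\to M_N(\C)$ with $\sum_x\e^{\kappa|x|}|\mu(x)|<\infty$. Its unit
is $\delta_e$. We say that $\mu$ \emph{has an exponential moment} if it belongs to some $\ell^1_\kappa$. The operator
$$
(H_\mu f)(x):=(\mu*f)(x)=\sum_y\mu(y)f(y^{-1}x)
$$
is then bounded in $\H:=\ell^2(\Gamma;\C^N)$. It is selfadjoint if $\mu=\mu^*$, where $\mu^*(x):=\mu(x^{-1})^*$.

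Bounded functions of $H_\mu$ commute with right translations, so they are convolutions by square summable functions.
For $z$ in the upper half-plane $\C_+$, the \emph{Green function} $G_z$ is defined by $(H_\mu-z)^{-1}=H_{G_z}$. The
spectral projection of a Borel set $I\subset\R$ is written $H_{P_I}$. The measure
$$
\nu(I):=\tr P_I(e)=\|P_I\|_2^2
$$
has the same null sets as the spectral resolution of $H_\mu$.

For $s\in\R$, let $\X_s$ be the Banach space of functions $F:\Gamma\to M_N(\C)$ such that
$$
\|F\|_{(s)}:=\sup_{n\ge0}\e^{-sn}b_n(F)<\infty,\qquad b_n(F):=\Big(\sum_{|x|=n}|F(x)|^2\Big)^{1/2}.
$$
We fix a number $\varepsilon>0$. All our statements hold for every choice of it.

\begin{Definition}\label{regular}
A point $\lambda\in\R$ is \emph{regular} if there are an integer $q\ge1$ and a holomorphic map $\Phi$ from a disc
centred at $0$ into $\X_\varepsilon$ such that
\begin{equation}\label{puiseux}
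G_z=\Phi\big((z-\lambda)^{1/q}\big)\qquad\text{for all }z\in\C_+\text{ close to }\lambda.
\end{equation}
A regular point at which one cannot take $q=1$ is a \emph{branch point}. The set of real points that are not regular
is denoted by $\E_\mu$.
\end{Definition}

\begin{Theorem}\label{thmA}
Let $\Gamma$ be a hyperbolic group and let $\mu=\mu^*$ have an exponential moment. Then $\E_\mu$ is a compact set of
Lebesgue measure zero, and
$$
\sigma_{\rm s}(H_\mu)\subset\E_\mu.
$$
On $\R\setminus\E_\mu$ the measure $\nu$ has a continuous density. This density is real analytic except at the branch
points, which can accumulate only at $\E_\mu$.
\end{Theorem}

To go further we use a condition of small cancellation type. We consider cell complexes of dimension at most two whose
faces are attached along simple closed edge paths. The number of edges of a face $\tau$ is denoted by $|\tau|$.

\begin{Definition}\label{sparse}
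Such a complex is \emph{sparse} if it is simply connected and if one can choose, for each face $\tau$, a set $O(\tau)$
of more than $\frac56|\tau|$ edges of $\tau$, in such a way that the sets $O(\tau)$ are pairwise disjoint.
\end{Definition}

No invariance is required of this choice.

\begin{Theorem}\label{thmB}
Let $\Gamma$ be a hyperbolic group having a subgroup of finite index that acts freely and cocompactly, by cellular
automorphisms, on a sparse complex. Let $\mu=\mu^*$ have finite support. Then $\E_\mu$ is finite, and its elements are
algebraic over the field generated by the entries of $\mu$. In particular $\H_{\rm sc}(H_\mu)=\{0\}$, and $H_\mu$ has
finitely many eigenvalues.
\end{Theorem}

\begin{Corollary}\label{generic}
Let $\Gamma$ have a finite $C'(1/42)$ presentation in which no relator is a proper power. Let $\mu=\mu^*:\Gamma\to\C$
have finite support, not contained in $\{e\}$. Then $H_\mu$ is purely absolutely continuous, and the density of $\nu$
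is real analytic outside a compact set with finitely many accumulation points.

For a random group of density less than $1/12$, the same conclusion holds simultaneously for all such $\mu$, with
probability tending to one as the length of the relators tends to infinity.
\end{Corollary}

The corollary applies to the adjacency operator of every locally finite Cayley graph of these groups, when they are
nontrivial. The generating set need not be related to the presentation.

\subsection{Comments and remarks}

(A) For a general hyperbolic group we do not exclude singular continuous spectrum inside the null set $\E_\mu$. We do
not know whether Theorem \ref{thmB} holds without the sparse complex, and the constants $5/6$ and $1/42$ are not
claimed to be optimal.

\medskip

(B) Both kinds of special points occur. For the adjacency operator of $\Z$ one has $\E_\mu=\{\pm2\}$. For the standard
Cayley graph of a nonabelian free group, $\E_\mu$ is empty and the two ends of the spectrum are branch points. The
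eigenvalues allowed by Theorem \ref{thmB} occur in the presence of torsion, for instance when $\mu$ is supported on a
finite subgroup.

\medskip

(C) If $\Gamma$ is torsion-free and $N=1$, the spectrum of $H_\mu$ is connected \cite{Pu}. Since $\E_\mu$ is nowhere
dense, Theorem \ref{thmA} then gives $\sigma_{\rm ac}(H_\mu)=\sigma(H_\mu)$ unless $H_\mu$ is a scalar. This includes
groups with Kazhdan's property (T), which have no nonzero morphism into $\R$.

\medskip

(D) Several ingredients have precedents. Equation \eqref{fixed} below takes the place of the finite algebraic systems
available on trees \cite{Ao,ABS}. Lalley \cite{La} applied a Lyapunov--Schmidt reduction to an infinite system of
generating functions on free products. Commutators of finite rank are central to Linnell's work on free groups
\cite{Li} and to the regularity results of Charlesworth and Shlyakhtenko \cite{CS}. Definition \ref{sparse} is
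modelled on Greendlinger's lemma \cite{LS}, and Lemma \ref{sard} is a version of the algebraic proof of Sard's theorem.

\section{Proof of the main results}\label{s3}

Both proofs use commutators with bounded functions whose gradient decays exponentially. Hyperbolic groups have many
such functions, and they replace the morphisms of \cite{MT}.

\subsection{A criterion for analytic continuation}

We recall two facts about $\Gamma$. First, the Gromov product $(u|v)_m:=\frac12\big(d(m,u)+d(m,v)-d(u,v)\big)$
satisfies
\begin{equation}\label{hyp}
(u|v)_m\ge\min\{(u|w)_m,(w|v)_m\}-\delta
\end{equation}
for some $\delta\ge0$. If $\alpha>0$ and $\e^{\alpha\delta}\le2$, Frink's lemma \cite[Sec.~2.2]{BS} gives for each
$m\in\Gamma$ a metric $d_m$ on $\Gamma$ with
\begin{equation}\label{visual}
\tfrac14\e^{-\alpha(u|v)_m}\le d_m(u,v)\le\e^{-\alpha(u|v)_m}\qquad(u\ne v).
\end{equation}
Given $\kappa$, we fix such an $\alpha\le\kappa/2$.

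Second, $\Gamma$ has the property of rapid decay \cite{Jo,dH}: there are $k\ge1$ and $C$ such that
\begin{equation}\label{RD}
\|f*f'\|_2+\|f'*f\|_2\le C\,\|(1+|\cdot|)^kf\|_2\,\|f'\|_2.
\end{equation}
Put $\|F\|_*:=\|(1+|\cdot|)^{-k}F\|_2$. By duality,
\begin{equation}\label{RDdual}
\|f*f'\|_*\le C\,\|f\|_2\,\|f'\|_2.
\end{equation}

We shall also use that the inclusion $\X_s\subset\X_{s'}$ is compact for $s<s'$, and that
\begin{equation}\label{transl}
\|f*F\|_{(s)}\le\sum_y(2|y|+1)\e^{|s||y|}|f(y)|\;\|F\|_{(s)}.
\end{equation}
Finally, let $K_F$ be the operator with kernel $F(u^{-1}v)$. It is conjugate to $H_F$ by the inversion of $\Gamma$.

\begin{Lemma}\label{quadratic}
There are bilinear maps $B_A$, depending linearly on $A\in\ell^1_\kappa$, with the following properties.
\begin{enumerate}
\item[(a)] If $|s|,|s'|\le\alpha/3$, then
$\|B_A(F,F')\|_{((s+s')/2)}\le C\|A\|_{\ell^1_\kappa}\|F\|_{(s)}\|F'\|_{(s')}$.
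\item[(b)] If $H_A$ is invertible in $\H$, with inverse $H_G$, then
\begin{equation}\label{fixed}
G=G(e)\delta_e+B_A(G,G).
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
For each $g\ne e$ choose a factorization $g=mm'$ with $|m|=\lfloor|g|/2\rfloor$ and $|m'|=\lceil|g|/2\rceil$. Put
$h_g:=\max\{0,1-4d_m(e,\cdot)\}$. Since $(e|g)_m=0$, we have $h_g(e)=1$ and $h_g(g)=0$. Define $B_A(F,F')(e):=0$ and
$$
B_A(F,F')(g):=\sum_{u,v}\big(h_g(v)-h_g(u)\big)F(u)A(u^{-1}v)F'(v^{-1}g).
$$
Part (b) follows by taking the entry $(e,g)$ in the identity $h_gK_G-K_Gh_g=K_G(K_Ah_g-h_gK_A)K_G$.

For (a), note that $|h_g(u)-h_g(v)|\le4\e^{-\alpha d(m,u)}\e^{\alpha d(u,v)}$ by \eqref{visual}. Put $f:=|F|$ and
$f':=(\e^{\alpha|\cdot|}|A|)*|F'|$. Then $\|f'\|_{(s')}\le C\|A\|_{\ell^1_\kappa}\|F'\|_{(s')}$ by \eqref{transl}, and
the substitution $u=mw$ gives
\begin{equation}\label{major}
|B_A(F,F')(g)|\le4\sum_{j\ge0}\e^{-\alpha j}\sum_{|w|=j}f(mw)f'(w^{-1}m').
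\end{equation}
As $(m^{-1}|m')_e=0$, each $w$ satisfies $(w|m')_e\le\delta$ or $(w|m^{-1})_e\le\delta$. Let $\Sigma_j(m,m')$ be the
part of the inner sum where $(w|m')_e\le\delta$.

Fix $n$, put $n_1:=\lfloor n/2\rfloor$ and $n_2:=\lceil n/2\rceil$, and let $m,m'$ run independently over the spheres
of radii $n_1,n_2$. Applying \eqref{RD} for each fixed $m'$, we obtain
$$
\sum_{m,m'}\Sigma_j(m,m')^2\le C(1+j)^{2k}\sum_{|l-n_1|\le j}b_l(f)^2
\sum_{\substack{|w|=j,\ |m'|=n_2\\(w|m')_e\le\delta}}f'(w^{-1}m')^2.
$$
In the last sum, a given element $y=w^{-1}m'$ occurs a bounded number of times. Indeed $(w^{-1}|y)_e\ge j-\delta$, so
by \eqref{hyp} two possible values of $w^{-1}$ are at distance at most $4\delta$. That sum is thus at most
$C\sum_{|l-n_2|\le j}b_l(f')^2$, and
$$
\Big(\sum_{m,m'}\Sigma_j(m,m')^2\Big)^{1/2}\le C(1+j)^{k+1}\e^{2\alpha j/3}\,\e^{(s+s')n/2}\|f\|_{(s)}\|f'\|_{(s')}.
$$
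The terms with $(w|m^{-1})_e\le\delta$ satisfy the same bound, by exchanging the roles of the two factors. Since
$g\mapsto(m,m')$ is injective, (a) follows from \eqref{major} by summing over $j$.
\end{proof}

The averaging of the exponents in (a) makes the derivative of the right-hand side of \eqref{fixed} compact. This
leads to the following criterion.

\begin{Proposition}\label{criterion}
Let $U$ be a disc centred at $\lambda\in\R$ and let $A:U\to\ell^1_\kappa$ be holomorphic. Assume that $H_{A(z)}$ is
invertible for $z\in U\cap\C_+$, with inverse $H_{G_z}$. If $\|G_{z_n}\|_*$ is bounded along one sequence
$z_n\to\lambda$ in $\C_+$, then $G_z$ has a representation \eqref{puiseux}.
\end{Proposition}

\begin{proof}
We may assume $\varepsilon\le\alpha/3$. Consider the holomorphic map
$\Lambda=(\Lambda_1,\Lambda_2):U\times\X_\varepsilon\to\X_\varepsilon\times\X_\varepsilon$ given by
$$
\Lambda_1(z,F):=F-F(e)\delta_e-B_{A(z)}(F,F),\qquad\Lambda_2(z,F):=A(z)*F-\delta_e.
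$$
Its zero set $Z$ contains the graph of the holomorphic map $z\mapsto G_z$. If $F\in\X_{\varepsilon/2}$, then
$1-\partial_F\Lambda_1(z,F)$ maps $\X_\varepsilon$ boundedly into $\X_{3\varepsilon/4}$, so it is compact in
$\X_\varepsilon$.

(i) \emph{Near each point $(z,G_z)$ with $z\in U\cap\C_+$, the set $Z$ coincides with the graph.} Conjugation by
$\e^{\gamma|\cdot|}$ changes $H_{A(z)}$ by an operator of norm at most $\sum_y|A(z)(y)|(\e^{\gamma|y|}-1)$. It
therefore preserves invertibility for small $\gamma\in(0,\alpha/3)$, and so $G_z\in\X_{-\gamma}$.

Let $D$ be in the kernel of $\partial_F\Lambda(z,G_z)$. Then
$$
D=D(e)\delta_e+B_{A(z)}(G_z,D)+B_{A(z)}(D,G_z).
$$
For $s\in[-\gamma,\varepsilon]$, Lemma \ref{quadratic} shows that $D\in\X_s$ implies $D\in\X_{(s-\gamma)/2}$. After
finitely many steps the exponent is negative, so $D$ is square summable. Since $A(z)*D=0$, we get $D=0$.

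Thus $\partial_F\Lambda(z,G_z)$ is injective. Its first component is a compact perturbation of the identity, so it is
bounded below. The lower bound persists for $z'$ near $z$. If $(z',F)\in Z$, Taylor's formula gives
$\|F-G_{z'}\|_{(\varepsilon)}\le C\|F-G_{z'}\|_{(\varepsilon)}^2$, which proves the claim.

(ii) \emph{Reduction to finite dimension.} The sequence $G_{z_n}$ is bounded in $\X_{\varepsilon/2}$. Along a
subsequence it converges in $\X_\varepsilon$ to some $F_0\in\X_{\varepsilon/2}$, and $(\lambda,F_0)\in Z$. The operator
$\partial_F\Lambda_1(\lambda,F_0)$ is Fredholm; let $P$ be a bounded projection onto its range. By the implicit
function theorem, the zero set of $P\Lambda_1$ is a finite-dimensional complex manifold near $(\lambda,F_0)$. In this
manifold $Z$ is the common zero set of a family of holomorphic functions, hence an analytic subset.

(iii) \emph{Conclusion.} We use the local structure of analytic sets \cite[\S\S5--6]{Ch}. By (i), the points
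$(z_n,G_{z_n})$ belong for large $n$ to the union of the one-dimensional irreducible components of $Z$. This union is
closed. Near $(\lambda,F_0)$ it consists of finitely many branches, each parametrized homeomorphically by a
holomorphic map $t\mapsto(z(t),\Phi(t))$ on a disc, with value $(\lambda,F_0)$ at $t=0$.

One branch contains infinitely many of our points, with parameters $t_n\to0$. On it $z(t)$ is not constant, so after
a change of coordinate $z(t)=\lambda+t^q$ for $|t|<r$. Multiplying $t$ by a root of unity, we may assume that some
$t_n$ lies in the sector $0<|t|<r$, $0<\arg t<\pi/q$. By (i), $\Phi(t)=G_{\lambda+t^q}$ near $t_n$. By the identity
theorem this holds in the whole sector.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{secA}

If $\lambda$ is regular, every other real point close to $\lambda$ is regular with $q=1$. Points outside the spectrum
are also regular with $q=1$. Hence $\E_\mu$ is compact, and branch points can accumulate only at $\E_\mu$.

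By \eqref{puiseux}, the Stieltjes transform $\tr G_z(e)$ of $\nu$ extends continuously to $\R\setminus\E_\mu$. On
this set $\nu$ is therefore absolutely continuous, with density $\pi^{-1}\im\tr G_{\lambda+i0}(e)$. This gives all the
assertions except the one on the measure of $\E_\mu$. By Proposition \ref{criterion}, applied to
$A(z)=\mu-z\delta_e$, it remains to prove that
\begin{equation}\label{ae}
\liminf_{\eta\downarrow0}\|G_{\lambda+i\eta}\|_*<\infty\qquad\text{for almost every }\lambda.
\end{equation}

Since $P_I=P_I*P_I$, inequality \eqref{RDdual} gives $\|P_I\|_*\le C\nu(I)$. Select finitely many coordinates in an
orthonormal basis for the Hilbert norm $\|\cdot\|_*$. The corresponding coordinates of $G_z$ form the vector
$$
g(z)=\int\frac{p(t)\,\d\nu(t)}{t-z},\qquad|p(t)|\le C.
$$
For a complex measure $m$ and a bounded interval $I$, Kolmogorov's inequality states that
$$
\int_I\Big|\int\frac{\d m(t)}{t-\lambda-i\eta}\Big|^{1/2}\d\lambda\le C_I\|m\|^{1/2}\qquad(\eta>0).
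$$
Apply it to $\d m=\langle\zeta,p\rangle\,\d\nu$, where $\zeta$ is a standard complex Gaussian vector, and take
expectations. The expectation of $|\langle\zeta,g\rangle|^{1/2}$ is a universal multiple of $|g|^{1/2}$, and that of
$\|m\|$ is at most $CN$. Hence $\int_I|g(\lambda+i\eta)|^{1/2}\d\lambda$ is bounded independently of $\eta$ and of the
selected coordinates. By monotone convergence the same bound holds for $\int_I\|G_{\lambda+i\eta}\|_*^{1/2}\d\lambda$.
Fatou's lemma gives \eqref{ae}. \qed

\subsection{Proof of Theorem \ref{thmB}}

Let $\Gamma_0$ be the subgroup in the statement and write $\Gamma=\bigsqcup_it_i\Gamma_0$. Then $H_\mu$ is the
convolution on $\Gamma_0$ by the block matrix $\big(\mu(t_ixt_j^{-1})\big)_{i,j}$, and the Green functions are related
in the same way. The word lengths are comparable and $\varepsilon$ is arbitrary. We may thus assume that $\Gamma$
itself acts freely and cocompactly on a sparse complex $X$.

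We shall attach to each $\lambda\in\E_\mu$ an operator-valued current on $X$ with no flux at infinity. We then show
that it is the boundary of a $2$-chain of bounded rank, and that this can happen only for finitely many $\lambda$.

Call $h:\Gamma\to\R$ a \emph{cut-off} if $|h(u)-h(v)|\le C\e^{-\gamma|u|}$ whenever $d(u,v)=1$, for some $C$ and
$\gamma>0$. Cut-offs are bounded. For matrix-valued functions put $\langle F,F'\rangle:=\sum_uF(u)^*F'(u)$,
$F_y(v):=F(v^{-1}y)$, and
$$
W_h(F,F'):=\sum_{u,v}\big(h(v)-h(u)\big)F(u)^*\mu(u^{-1}v)F'(v).
$$
Since $\mu$ has finite support, $W_h$ is a bounded form for the norm $\|\e^{-\gamma|\cdot|/2}F\|_2$.

\begin{Lemma}\label{states}
Let $\lambda\in\E_\mu$. There are functions $\xi_n:\Gamma\to M_N(\C)$ with $\|\xi_n\|_2=1$ and
$\|\mu*\xi_n-\lambda\xi_n\|_2\to0$, such that $\varphi^n:=\xi_n*\xi_n^*$ satisfies
$W_h(\varphi^n_x,\varphi^n_y)\to0$ for every cut-off $h$ and all $x,y\in\Gamma$.
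\end{Lemma}

\begin{proof}
For $s\in(0,1]$ and $z\in\C_+$, put
$$
w(x):=(1+s|x|)^k,\quad\rho:=\|G_z/w\|_2,\quad\xi:=\frac{G_z}{\rho w},\quad r:=\frac{\xi^*}{\rho w},\quad\beta:=G_z*r.
$$
By Proposition \ref{criterion}, $\rho\ge\|G_z\|_*\to\infty$ as $z\to\lambda$. The weight $w$ is symmetric and
submultiplicative. Hence $w(x)/w(y^{-1}x)$ and its inverse differ from $1$ by at most $w(y)-1$. With
$\varphi:=\xi*\xi^*$, this gives
\begin{align}
\|\mu*\xi-z\xi\|_2&\le\sqrt N/\rho+\sum_y|\mu(y)|\big(w(y)-1\big),\label{appr1}\\
|\beta-\varphi|&\le(w-1)\,\big(|\xi|*|\xi^*|\big).\label{appr2}
\end{align}
By \eqref{RDdual} and \eqref{appr2}, for fixed $h,x,y$ the difference
$W_h(\beta_x,\beta_y)-W_h(\varphi_x,\varphi_y)$ tends to zero as $s\to0$, uniformly in $z$.

Next, $w(x)\le2^k\big(w(xy)+w(y)\big)$. Together with \eqref{RD} and \eqref{RDdual}, this yields
$\|(F*f)/w\|_2\le C_s\|F/w\|_2\|wf\|_2$ for some $C_s\ge1$. As $\|wr\|_2=1/\rho$, we get $\|\beta/w\|_2\le C_s$.

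The function $\beta$ is square summable and $(K_\mu-z)\beta_y=r_y$. Therefore
$$
W_h(\beta_x,\beta_y)=\langle r_x,h\beta_y\rangle-\langle\beta_x,hr_y\rangle-2i\,\im z\,\langle\beta_x,h\beta_y\rangle.
$$
Each of the first two terms is at most $C_s\|h\|_\infty w(x^{-1}y)/\rho$. Taking the trace for $h=1$ and $x=y=e$, we
find $\im z\,\|\beta\|_2^2\le C_s/\rho$. Consequently
$$
|W_h(\beta_x,\beta_y)|\le4C_s\|h\|_\infty\,w(x^{-1}y)/\rho.
$$
It suffices to choose $s_n\to0$, and then $z_n\to\lambda$ such that $C_{s_n}/\rho_n\to0$.
\end{proof}

We pass to the limit along a free ultrafilter. Let $\K$ be the Hilbert space ultrapower of $\H$, that is, the space of
bounded sequences $f=(f_n)$ modulo those whose norm has limit zero. Left translations induce a unitary representation
$\pi$ in $\K$. Multiplication by the indicator of a set $S\subset\Gamma$ induces an orthogonal projection $Q(S)$.
These projections are finitely additive, and $\pi(g)Q(S)\pi(g)^{-1}=Q(gS)$.

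Define $\Psi_u:\K\to\C^N$ by $\Psi_uf:=\lim_n\sum_x\xi_n(u^{-1}x)f_n(x)$. Put $\Psi:=\Psi_e$ and $\Psi':=\Psi^*$. Then
$\Psi_u=\Psi\pi(u)^{-1}$, $\Psi_u\Psi_v^*=\lim_n\varphi^n(u^{-1}v)$, and
\begin{equation}\label{eigen}
\sum_v\mu(v)\Psi\pi(v)^{-1}=\lambda\Psi,\qquad\sum_v\pi(v)^{-1}\Psi'\mu(v)=\lambda\Psi',\qquad\tr(\Psi\Psi')=1.
\end{equation}
The second equation is the adjoint of the first. We introduce the operators
\begin{equation}\label{j}
j(u,v):=\pi(u)\Psi'\mu(u^{-1}v)\Psi\pi(v)^{-1}.
\end{equation}
They have rank at most $N$, and $j(u,v)^*=j(v,u)$.

For $f\in\K$, let $m_f(u):=\lim_n\sum_x|\xi_n(u^{-1}x)|\,|f_n(x)|$. By \eqref{RDdual}, for every finite partition
$(S_i)$ of $\Gamma$,
\begin{equation}\label{mf}
\sum_i|\Psi_uQ(S_i)f|\le m_f(u),\qquad\|m_f\|_*\le C\|f\|.
\end{equation}
We claim that, for every cut-off $h$,
\begin{equation}\label{flux}
\sum_{u,v}\big(h(v)-h(u)\big)\langle f,j(u,v)f'\rangle=0\qquad(f,f'\in\K).
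\end{equation}
By \eqref{mf} the left-hand side is a bounded sesquilinear form. If $f=\Psi_x^*c$ and $f'=\Psi_y^*c'$, it equals
$\lim_nc^*W_h(\varphi^n_x,\varphi^n_y)c'=0$. The limit and the sum may be exchanged because $\|\varphi^n\|_*$ is
bounded. If $f$ or $f'$ is orthogonal to the ranges of all the $\Psi_x^*$, every term vanishes. This proves
\eqref{flux}.

We now place the current on $X$. Orient the edges $a$ and the faces $\tau$ invariantly, with incidence numbers
$[\tau:a]\in\{0,\pm1\}$. Chains may have infinite support, and $(\partial F)_a:=\sum_\tau[\tau:a]F_\tau$. An
operator-valued chain is \emph{equivariant} if $F_{gc}=\pi(g)F_c\pi(g)^{-1}$ for every cell $c$. The symbol $\sum'$
denotes a finite sum over representatives of the $\Gamma$-orbits of cells.

Fix a vertex $o$. Choose finitely supported rational $1$-chains $p(u,v)$ with boundary $vo-uo$, such that
$p(gu,gv)=g\,p(u,v)$. After antisymmetrizing, we may assume $p(v,u)=-p(u,v)$. Put
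\begin{equation}\label{J}
J_a:=i\sum_{u,v}p(u,v)_a\;j(u,v).
\end{equation}
The sum is finite. The chain $J$ is equivariant and selfadjoint, and $\rank J_a$ is bounded independently of $\lambda$.

By cocompactness, there is $\vartheta<1/6$ such that each set $O(\tau)$ has at least $(1-\vartheta)|\tau|$ elements.
For an edge $a$ of $\tau$, put
$$
Q_{a,\tau}:=Q\big(\{x\in\Gamma:x^{-1}a\in O(x^{-1}\tau)\}\big),\qquad Q^\perp_{a,\tau}:=1-Q_{a,\tau}.
$$
This family is equivariant, and Definition \ref{sparse} gives
\begin{equation}\label{own}
\sum_{\tau\supset a}Q_{a,\tau}\le1,\qquad\sum_{a\subset\tau}Q^\perp_{a,\tau}\le\vartheta|\tau|.
\end{equation}

\begin{Lemma}\label{filling}
There is an equivariant $2$-chain $F$ of selfadjoint trace class operators such that $\partial F=J$.
\end{Lemma}

\begin{proof}
(i) \emph{An approximate left inverse of $\partial$.} For a $1$-chain $Y$, put
$$
(TY)_\tau:=\frac1{|\tau|}\sum_{a\subset\tau}[\tau:a]\,Q_{a,\tau}Y_aQ_{a,\tau},
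$$
and let $R:=1-T\partial$. Then
\begin{equation}\label{R}
|\tau|(RF)_\tau=\sum_{a\subset\tau}\big(Q^\perp_{a,\tau}F_\tau+Q_{a,\tau}F_\tau Q^\perp_{a,\tau}\big)
+\sum_{a\subset\tau}\ \sum_{\tau'\supset a,\ \tau'\ne\tau}\pm\,Q_{a,\tau}F_{\tau'}Q_{a,\tau}.
\end{equation}
Let $\n$ be a seminorm on operators, possibly taking the value $\infty$, such that
\begin{equation}\label{adm}
\sum_i\n(P_iBP_i')\le\Big\|\sum_iP_i\Big\|^{1/2}\Big\|\sum_iP_i'\Big\|^{1/2}\n(B)
\end{equation}
for all finite families of projections $P_i,P_i'$ of the form $Q(S)$. By \eqref{own}, the first sum in \eqref{R} has
seminorm at most $2\sqrt\vartheta\,|\tau|\,\n(F_\tau)$. For fixed $\tau'$, the projections $Q_{a,\tau}$ with
$a\subset\tau'$ and $\tau\ne\tau'$ add up to at most $\vartheta|\tau'|$. So, as $\tau$ varies, the terms of the second
sum containing $F_{\tau'}$ have total seminorm at most $\vartheta|\tau'|\,\n(F_{\tau'})$.

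Now $2\sqrt\vartheta+\vartheta<1$. Put $\omega(c):=\e^{-\gamma\,{\rm dist}(o,c)}$ for each cell $c$. If $\gamma>0$ is
small enough, $R$ is therefore a strict contraction for the seminorm
\begin{equation}\label{weighted}
\sum_\tau\omega(\tau)\,|\tau|\,\n(F_\tau).
\end{equation}

The trace norm satisfies \eqref{adm}, by the singular value decomposition and the Cauchy--Schwarz inequality. Summing
over orbits instead, we see that $R$ is also a strict contraction on equivariant chains for the norm
$\sum'_\tau|\tau|\,\|F_\tau\|_1$. Hence
$$
F:=\sum_{n\ge0}R^nTJ
$$
is an equivariant chain of selfadjoint trace class operators. We have to prove that $\partial F=J$.

(ii) \emph{A filling by bounded operators.} Let $\ell^1_\omega$ denote the spaces of scalar chains that are summable
with weight $\omega$. The estimate for \eqref{weighted} also applies in the Hilbert space $\C$, with $Q(S)$ replaced by
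the number $1_S(e)$. With the corresponding operators $T_0$ and $R_0$, the series $\Theta:=\sum_nR_0^nT_0$ is bounded
between the spaces $\ell^1_\omega$, and $\Theta\partial=1$.

For $f,f'\in\K$, let
$$
\n(B):=\sup\sum_{l,l'}\big|\langle Q(S_l)f,BQ(S_{l'})f'\rangle\big|,
$$
the supremum being taken over finite partitions $(S_l)$ of $\Gamma$. This seminorm dominates $|\langle f,Bf'\rangle|$.
It satisfies \eqref{adm}. Indeed, the sums increase under refinement. For a partition adapted to all the $P_i$ and
$P_i'$, each pair $(l,l')$ is counted at most $\min\{\|\sum P_i\|,\|\sum P_i'\|\}$ times on the left of \eqref{adm}.

By \eqref{mf}, $\n(j(u,v))\le|\mu(u^{-1}v)|\,m_f(u)m_{f'}(v)$. The orbit map $u\mapsto uo$ is a quasi-isometry, so
\eqref{mf} also gives
\begin{equation}\label{Jsum}
\sum_a\omega(a)\,\n(J_a)\le C\|f\|\,\|f'\|.
\end{equation}
We can thus define bounded operators $F^0_\tau$ by
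$\langle f,F^0_\tau f'\rangle:=(\Theta\langle f,Jf'\rangle)_\tau$. Since
$\sum_\tau\omega(\tau)|\Theta(\tau,a)|\le C\omega(a)$, the quantity \eqref{weighted} is finite for $F^0$.

Fix an edge $a_0$. The functional $Y\mapsto(Y-\partial\Theta Y)_{a_0}$ is bounded on $\ell^1_\omega$ and vanishes on
boundaries. It is therefore given by a real $1$-cocycle $c$ with $|c(a)|\le C\omega(a)$. As $X$ is simply connected,
$c$ is the gradient of a function on the vertices, whose restriction to $\Gamma o$ is a cut-off. By \eqref{flux} and
\eqref{J}, the functional vanishes at $\langle f,Jf'\rangle$. Hence $\partial F^0=J$.

(iii) It follows that $F^0=TJ+RF^0$, so $F^0-\sum_{n<m}R^nTJ=R^mF^0$. The right-hand side tends to zero in the
seminorm \eqref{weighted}, for every choice of $f,f'$. Thus $F^0=F$.
\end{proof}

The next lemma is an isoperimetric inequality in which rank plays the role of area.

\begin{Lemma}\label{ranks}
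The chain $F$ of Lemma \ref{filling} satisfies
$$
(1-6\vartheta)\,{\sum_\tau}'\,|\tau|\rank F_\tau\le{\sum_a}'\rank J_a.
$$
\end{Lemma}

\begin{proof}
For $\eta>0$, let $g(t):=t/(t+\eta)$. This function is operator monotone on $[0,\infty)$. For positive trace class
operators $B,B'$ we have $\Tr B(B+B'+\eta)^{-1}\le\Tr B(B+\eta)^{-1}$, and therefore
\begin{equation}\label{subadd}
\Tr g(B+B')\le\Tr g(B)+\Tr g(B').
\end{equation}
Write $B^\pm$ for the positive and negative parts of a selfadjoint operator. Put $Y_\tau:=g(F_\tau^+)-g(F_\tau^-)$.
Then $\|Y_\tau\|_1$ is finite, and it increases to $\rank F_\tau$ as $\eta\downarrow0$.

Fix an edge $a$. The equation $(\partial F)_a=J_a$ can be written
$$
J_a^-+\sum_{\tau\supset a}\big([\tau:a]F_\tau\big)^+=J_a^++\sum_{\tau\supset a}\big([\tau:a]F_\tau\big)^-=:M.
$$
For $\tau\supset a$ we have $F_\tau^\pm\le M$, hence $-g(M)\le Y_\tau\le g(M)$. It follows that
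$\|Q_{a,\tau}Y_\tau Q_{a,\tau}\|_1\le\Tr\big(Q_{a,\tau}\,g(M)\big)$. We sum over $\tau$ using \eqref{own}, and apply
\eqref{subadd} to both expressions for $M$. This gives
\begin{equation}\label{upper}
\sum_{\tau\supset a}\|Q_{a,\tau}Y_\tau Q_{a,\tau}\|_1\le\Tr g(M)\le\tfrac12\rank J_a+\tfrac12\sum_{\tau\supset a}\|Y_\tau\|_1.
\end{equation}

For a lower bound, write $QYQ=Y-Q^\perp Y-YQ^\perp+Q^\perp YQ^\perp$ and take the trace against the sign of $Y$. Since
$\|Q^\perp YQ^\perp\|_1\le\Tr(Q^\perp|Y|)$, we obtain $\|QYQ\|_1\ge\|Y\|_1-3\Tr(Q^\perp|Y|)$. By \eqref{own},
\begin{equation}\label{lower}
\sum_{a\subset\tau}\|Q_{a,\tau}Y_\tau Q_{a,\tau}\|_1\ge(1-3\vartheta)\,|\tau|\,\|Y_\tau\|_1.
\end{equation}
Sum \eqref{upper} over the orbits of edges and \eqref{lower} over the orbits of faces. The two left-hand sides are
equal, so $(\frac12-3\vartheta)\sum'_\tau|\tau|\,\|Y_\tau\|_1\le\frac12\sum'_a\rank J_a$. Let $\eta\downarrow0$.
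\end{proof}

The last step is algebraic.

\begin{Lemma}\label{sard}
Let $\KK_0\subset\KK$ be fields containing the subfield of $\C$ generated by $i$ and the entries of $\mu$. Let $\pi$ be
a representation of $\Gamma$ in a $\KK$-vector space $V$. Assume that $\lambda\in\KK$ and the linear maps
$\Psi:V\to\KK^N$, $\Psi':\KK^N\to V$ satisfy \eqref{eigen}, and define $J$ by \eqref{j} and \eqref{J}. If
$J=\partial F$ for an equivariant chain $F$ of finite rank operators, then $\lambda$ is algebraic over $\KK_0$.
\end{Lemma}

\begin{proof}
Otherwise, the characteristic being zero, there is a derivation $D$ of $\KK$ that vanishes on $\KK_0$ and satisfies
$D\lambda=1$. Applying $D$ to the coordinates in a basis of $V$ gives an additive map $\nabla:V\to V$ with
$\nabla(tf)=(Dt)f+t\nabla f$.

Choose representatives $x$ of the orbits of vertices, including $o$, and put $\nabla_{gx}:=\pi(g)\nabla\pi(g)^{-1}$.
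For an edge $a$ from $x$ to $y$, the difference $c_a:=\nabla_y-\nabla_x$ is $\KK$-linear. The family $(c_a)$ is
equivariant, and its sum around each face is zero. Using the trace of finite rank operators, we get
$$
{\sum_a}'\Tr(c_aJ_a)={\sum_\tau}'\Tr\Big(\sum_a[\tau:a]\,c_aF_\tau\Big)=0.
$$
By \eqref{J}, the same sum equals $i\sum_v\Tr\big((\nabla_{vo}-\nabla)\,j(e,v)\big)$.

Regard $\Psi'$ as a row of $N$ vectors, on which $\nabla$ acts entrywise. This action commutes with right
multiplication by $\mu(v)$. Hence \eqref{eigen} gives
\begin{align*}
\sum_v\Tr\big((\nabla_{vo}-\nabla)\,j(e,v)\big)
&=\tr\Big(\Psi\,\nabla\sum_v\pi(v)^{-1}\Psi'\mu(v)\Big)-\tr\Big(\sum_v\mu(v)\Psi\pi(v)^{-1}\nabla\Psi'\Big)\\
&=\tr\big(\Psi\,\nabla(\lambda\Psi')\big)-\lambda\tr(\Psi\,\nabla\Psi')=D\lambda=1.
\end{align*}
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Lemmas \ref{filling}, \ref{ranks} and \ref{sard}, with $\KK=\C$, give the assertion on algebraicity.

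Suppose that $\E_\mu$ contains distinct points $\lambda_1,\lambda_2,\dots$ Construct $\K,\pi,\Psi,\Psi',F$ for each of
them, and take the algebraic ultraproduct of these data along a free ultrafilter. We obtain data of the same kind over
an ultrapower $\KK$ of the field $\C$. Equivariance, the relations \eqref{eigen} and the equation $J=\partial F$
persist, since each involves a fixed finite number of terms. The operators $F_\tau$ still have finite rank, because
the bound in Lemma \ref{ranks} does not depend on $\lambda_n$. The element $\lambda=(\lambda_n)\in\KK$ is
transcendental over $\C$, since a nonzero polynomial has finitely many roots. This contradicts Lemma \ref{sard} with
$\KK_0=\C$. Hence $\E_\mu$ is finite, and the last assertion follows from Theorem \ref{thmA}.
\end{proof}

\section{Examples}\label{s4}

\subsection{Small cancellation groups and random groups}

We list relators only once up to cyclic permutation and inversion. A finite $C'(1/6)$ presentation without proper
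powers defines a torsion-free hyperbolic group. Its Cayley complex $X$ is contractible, and the boundaries of the
faces are embedded \cite{LS}. Sparseness can then be deduced from the usual isoperimetric inequality.\begin{Proposition}\label{hall}
Assume that every reduced van Kampen diagram $\Delta$ over such a presentation satisfies
\begin{equation}\label{iso}
|\partial\Delta|\ge c\sum_{\tau\in\Delta}|\tau|.
\end{equation}
Then there are pairwise disjoint sets $O(\tau)$, each consisting of $\lfloor c|\tau|\rfloor$ edges of $\tau$.
\end{Proposition}

\begin{proof}
Let $\mathcal S$ be a finite set of faces of $X$. Its boundary modulo $2$ is an edge-disjoint union of simple closed
paths. Fill each of them with a reduced diagram. Since $H_2(X;\Z/2)=0$, the images of these diagrams add up to
$\mathcal S$ modulo $2$. Each face of $\mathcal S$ thus occurs in one of them. By \eqref{iso}, the faces of
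$\mathcal S$ contain at least $c\sum_{\tau\in\mathcal S}|\tau|$ distinct edges. Now apply Hall's marriage theorem, for
an infinite family of finite sets, to $\lfloor c|\tau|\rfloor$ copies of the edge set of each face.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
A $C'(\theta)$ presentation with $\theta<1/6$ satisfies \eqref{iso} with $c=1-6\theta$ \cite[Sec.~3]{OOS}. For
$\theta=1/42$ this gives $c=6/7$. A face sharing an edge with another face has $|\tau|>42$, and then
$\lfloor\frac67|\tau|\rfloor>\frac56|\tau|$. Any other face can be given all its edges. So $X$ is sparse.

A random presentation of density $\varrho<1/12$, with relators of length $L$, is $C'(1/6)$ without proper powers with
probability tending to one. For any fixed $c<1-2\varrho$, it also satisfies \eqref{iso} with probability tending to one
\cite{Ol}. Choosing $c>5/6$, we see that $X$ is sparse for large $L$.

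Theorems \ref{thmA} and \ref{thmB} now apply, and it remains to exclude eigenvalues. Finitely presented $C'(1/6)$
groups are virtually compact special \cite{Wi,Ag}, so they satisfy the strong Atiyah conjecture over $\C$ \cite{Sc,JZ}.
For a torsion-free group this says that the kernel of every matrix over $\C[\Gamma]$ has integer von Neumann dimension.
Since $\mu-\lambda\delta_e\ne0$, the kernel of $H_\mu-\lambda$ has dimension less than $1$, so it is trivial.
\end{proof}

\begin{Example}
Random groups of positive density less than $1/12$ have no nontrivial action on a tree, and their boundary is the
Menger curve \cite{DGP}. In particular they have no nonzero morphism into $\R$, so the subspaces used in \cite{MT} to
bound the singular subspace are equal to $\H$. Corollary \ref{generic} shows that the singular subspace is $\{0\}$.
\end{Example}

\begin{Example}
The standard presentation of a closed orientable surface group of genus at least $11$ is $C'(1/42)$. Every cocompact
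discrete group of isometries of the hyperbolic plane has such a subgroup of finite index. Thanks to the matrix
coefficients, Theorems \ref{thmA} and \ref{thmB} apply to every invariant selfadjoint operator of finite range on a
cocompactly periodic hyperbolic tiling. Its density of states is real analytic outside a compact set with finitely
many accumulation points.
\end{Example}

\subsection{Locally compact groups and covering manifolds}

The main conclusion of Theorem \ref{thmA} extends to compact operators as coefficients.

\begin{Proposition}\label{compact}
Let $\Gamma$ be hyperbolic and let $\mathfrak h$ be a separable Hilbert space. Let $\mu=\mu^*$ take values in the
compact operators on $\mathfrak h$, with an exponential moment in operator norm. There is a closed null set
$\E\subset\R$ such that $z\mapsto G_z(x)$ continues holomorphically across $\R\setminus\E$ for every $x$, and
$\sigma_{\rm s}(H_\mu)\subset\E$.
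\end{Proposition}

\begin{proof}
Fix $\eta>0$ and take $\varepsilon\le\kappa$. Write $\mu$ in blocks $\mu_{ij}$ relative to a finite rank projection
$\Pi$ and to $1-\Pi$. We can choose $\Pi$ so that $\sum_x\e^{\kappa|x|}\|\mu_{22}(x)\|<\eta$. For $|z|>\eta$, the
convolution inverse $D_z$ of $\mu_{22}-z\delta_e$ is holomorphic for this weighted norm. So is
$$
A(z):=\mu_{11}-z\delta_e-\mu_{12}*D_z*\mu_{21}.
$$
For $z\in\C_+$ with $|z|>\eta$, the Schur complement formula says that $\Pi G_z\Pi$ is the inverse of $A(z)$, and that
$$
G_z=D_z+(\delta_e-D_z*\mu_{21})*(\Pi G_z\Pi)*(\delta_e-\mu_{12}*D_z).
$$
The proof of \eqref{ae} applies to $\Pi G_z\Pi$, since $\|\Pi P_I\Pi\|_*\le C\tr\big(\Pi P_I(e)\Pi\big)$. By
Proposition \ref{criterion}, $\Pi G_z\Pi$ has a representation \eqref{puiseux} at almost every real $\lambda$ with
$|\lambda|>\eta$. One can take $q=1$ at all but countably many of these points. By the last formula, all the $G_z(x)$
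then continue holomorphically to a common disc around $\lambda$. The set of points with this property is open, and it
has full measure because $\eta$ is arbitrary. On it, the spectral measures of all finitely supported vectors are
absolutely continuous.
\end{proof}

\begin{Example}
Let $Y$ be a second countable locally compact group containing a hyperbolic group $\Gamma$ as a cocompact lattice, and
let $a=a^*\in C_c(Y)$. Write $Y=\bigsqcup_{x\in\Gamma}\Omega x$ with $\Omega$ Borel and relatively compact. Convolution
by $a$ in $L^2(Y)$ is $H_\mu$, where $\mu(x)$ is the Hilbert--Schmidt operator in $L^2(\Omega)$ with kernel
$a(sxt^{-1})$. This $\mu$ has finite support, so Proposition \ref{compact} applies.
\end{Example}

\begin{Example}
Let $M$ be a closed Riemannian manifold with hyperbolic fundamental group, for instance a negatively curved one. Let
$\Delta\ge0$ be the Laplacian of its universal cover. The heat kernel satisfies Gaussian upper bounds \cite{CLY}, so
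Proposition \ref{compact} applies to $\e^{-\Delta}$, with $\mathfrak h$ the $L^2$ space of a fundamental domain.
Outside a closed null set, $\Delta$ is therefore purely absolutely continuous, and the spectral measure of every
compactly supported $L^2$ function has a real analytic density.
\end{Example}

\end{document}
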